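\documentclass[12pt,letterpaper]{article}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Definition}[theorem]{Definition}
\newcommand{\E}{\textup{E}}
\renewcommand{\P}{\textup{P}}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\si}{\sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\tq}{\tilde q}
\newcommand{\cD}{{\cal D}}
\newcommand{\cF}{{\cal F}}
\newcommand{\inv}{\operatorname{inv}}

\begin{document}

\title{Sorting from Noisy Information in Optimal Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the computation of an exact maximum likelihood order of $n$ elements from noisy data. Braverman and Mossel solved this problem for two kinds of data, in polynomial time whose exponent grows with the noise. We solve both problems in optimal time, at every fixed noise level.
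\begin{itemize}
\item {\em Noisy orders.} Given $r$ samples from the Mallows model with parameter $\be$, a deterministic algorithm always returns a maximum likelihood order. It takes time $2^{O(1+1/\be)}rn$ with high probability, which is linear in the input size.
\item {\em Noisy comparisons.} If each pair can be compared once, and the answer is correct with probability at least $1/2+\la$, then with high probability an order with the fewest disagreements is found in time $O(\la^{-2}n\log n)$. The dependence on both $n$ and $\la$ is optimal. The previous bound was $n^{O(\la^{-4})}$, and even approximate sorting in time $O(n\log n)$ was known only for $\la>1/4$. The result extends to arbitrary independent signals whose two possible distributions are separated in Hellinger distance.
\end{itemize}
When the comparisons are correct with probability exactly $1/2+\la$, we also find the asymptotics of the largest dislocation in a maximum likelihood order $\si$. With $\pi$ the true order,
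\[
\max_a|\si(a)-\pi(a)|=(2+o(1))\,\frac{\ln n}{-\ln(1-4\la^2)} .
\]
\end{abstract}

\section{Introduction}

This paper is about the cost of sorting when the data are unreliable and cannot be collected again. The results of a finished tournament are one example, and the rankings submitted by a panel are another. The natural answer in both cases is the order that best explains the data. Finding it is NP-hard in the worst case, but Braverman and Mossel~\cite{BM08,BM09} showed that it takes polynomial time when the data are a random perturbation of a true order. The degree of their polynomial tends to infinity with the noise. We show that the noise need only cost a constant factor.

Throughout, an order is a permutation $\si$ of $[n]=\{1,\dots,n\}$, and $\si(a)$ is the position of the element $a$. The data give real {\em scores} $q(a,c)=-q(c,a)$, which measure the evidence that $a$ comes before $c$. An order is {\em optimal} if it maximizes
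\[
s_q(\si)=\sum_{\si(a)<\si(c)}q(a,c).
\]

\subsection{Aggregating rankings: the Mallows model}

Let $d_K$ be the Kemeny distance, which counts the pairs on which two orders disagree.

\begin{Definition}
The Mallows model~\cite{Mal57} with true order $\pi$ and parameter $\be>0$ gives an order $\pi'$ probability proportional to $e^{-\be d_K(\pi',\pi)}$. The {\em Mallows Reconstruction Problem} is to minimize $\sum_i d_K(\pi_i,\si)$ over $\si$, given independent samples $\pi_1,\dots,\pi_r$.
\end{Definition}

The minimizers are the maximum likelihood orders. They are also the optimal orders when $q(a,c)$ is the number of samples with $a$ before $c$ minus the number with $c$ before $a$. For arbitrary inputs the problem is NP-hard already when $r=3$~\cite{Pet26,Mad26}. For Mallows samples, the algorithm of~\cite{BM09} fails with probability at most $n^{-\al}$ and takes time
\[
n^{1+O(\al/(\be r))}\,2^{O(\al/\be+1/\be^2)}\log^2n .
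\]
An extension to incomplete rankings appears in~\cite{FKS21}.

\subsection{Aggregating noisy comparisons}

\subsubsection{The sorting model}

In the {\em Noisy Signal Aggregation} (NSA) problem of~\cite{BM09}, each pair $\{a,c\}$ emits one signal. The signal has law $\cD_{a<c}$ or $\cD_{c<a}$ according to the true order $\pi$, and different signals are independent. The maximum likelihood orders are the optimal orders for the scores $q(a,c)=\frac12\ln(d\cD_{a<c}/d\cD_{c<a})$. In the {\em simple} case (SNSA) the signal is a comparison that is correct with probability $1/2+\la$, where $0<\la<1/2$. We make one assumption on the scores.

\begin{Definition}\label{def:sep}
The scores are {\em $\ga$-separated} if they are independent for different pairs and
\[
\E\, e^{-q(a,c)}\le e^{-\ga}\qquad\text{whenever }\pi(a)<\pi(c).
\]
\end{Definition}

In an NSA problem the left side is the Hellinger affinity $\int\sqrt{d\cD_{a<c}\,d\cD_{c<a}}$. So the assumption says only that the two laws of a signal are uniformly distinguishable. The scores need not be bounded or identically distributed. For SNSA the best constant is $\ga=-\frac12\ln(1-4\la^2)$. Comparisons with unknown and unequal error probabilities, all at most $1/2-\la$, become $2\la^2$-separated when scored $\pm2\la$, by Hoeffding's lemma.

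\subsubsection{Earlier work}

With scores $\pm1$ we are solving the feedback arc set problem on a tournament, which is NP-hard~\cite{Alo06}. The algorithm of~\cite{BM08,BM09} solves SNSA in time $n^{O((\al+1)\la^{-4})}$ with $O_{\la,\al}(n\log n)$ queries. For the class of {\em strongly $\ga$-biased} signals it takes time $n^{\tilde O((\al+1)\ga^{-3})}$. Those papers also prove that the {\em dislocations} $|\si(a)-\pi(a)|$ of an optimal order have maximum $O(\log n)$ and sum $O(n)$. To our knowledge no faster exact algorithm has been given; see the discussions in~\cite{KSY24,GLLP25}.

Later algorithms give up exactness and aim at small dislocations. Klein, Penninger, Sohler and Woodruff~\cite{KPSW11} obtained maximum dislocation $O(\log n)$ in time $O(n^2)$ for error probability $p\le1/20$. Geissmann, Leucci, Liu and Penna obtained both dislocation bounds in time $O(n\log n)$, first for $p<1/16$~\cite{GLLP19} and then for $p<1/4$~\cite{GLLP25}. When $p$ is only an upper bound on the error probabilities they require $p<1/11$. They leave the full range $p<1/2$ as an open problem. Statistical rates for the model are studied in~\cite{MWR18}.

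\subsection{Main Results}

We use a RAM with words of $O(\log n)$ bits, in which reading, adding, comparing and rounding scores take unit time. The parameters $\al,\be,\ga,\la$ are fixed and $n$ is sufficiently large in terms of them. In running times, the constants in $O(\cdot)$ are absolute unless a subscript says otherwise. We have not tried to control how large $n$ must be, and we make no claim about $\la$ tending to $0$ with $n$.

\subsubsection{Mallows reconstruction}

\begin{theorem}\label{thm:mallows}
There is a deterministic algorithm that finds an optimal order for any rankings $\pi_1,\dots,\pi_r$. If these are Mallows samples with parameter $\be$, then for every $r\ge1$ its running time is at most $2^{O(1+1/\be)}rn$, both in expectation and except with probability $n^{-\al}$.
\end{theorem}

\subsubsection{Simple noisy comparisons}

\begin{theorem}\label{thm:simple}
Let $\la,\al>0$, and suppose that the comparisons err independently, each with probability at most $1/2-\la$. There is a randomized algorithm that runs in time $O((\al+1)\la^{-2}n\log n)$ and, except with probability $n^{-\al}$, outputs an order that disagrees with the fewest comparisons.
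\end{theorem}

In Section~\ref{sec:query} we check that $\Omega(\la^{-2}n\log n)$ queries are necessary. Together with the dislocation bounds for optimal orders, Theorem~\ref{thm:simple} also solves the open problem of~\cite{GLLP25}.

\subsubsection{General signals}

Theorem~\ref{thm:simple} is the case $\ga=2\la^2$ of our main result.

\begin{theorem}\label{thm:main}
Let $0<\ga\le1$ and $\al>0$. There is a randomized algorithm that runs in time $O((\al+1)\ga^{-1}n\log n)$ and, given $\ga$-separated scores, outputs an optimal order except with probability $n^{-\al}$.
\end{theorem}

\begin{corollary}\label{cor:biased}
The same holds for the NSA problem on strongly $\ga$-biased signals.
\end{corollary}

The starting point of the proof is a new bound on optimal orders, whose leading constant is sharp.

\begin{theorem}\label{thm:dist}
Let $\ga,\al>0$. For $\ga$-separated scores, except with probability $n^{-\al}$, every optimal order $\si$ satisfies
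\[
\sum_a|\si(a)-\pi(a)|=O_\ga(n),\qquad
\max_a|\si(a)-\pi(a)|\le(1+\al+o(1))\,\ga^{-1}\ln n .
\]
For SNSA, with $\ga=-\frac12\ln(1-4\la^2)$, with probability $1-o(1)$ every optimal order has maximum dislocation $(1+o(1))\ga^{-1}\ln n$.
\end{theorem}

\subsection{Techniques}

As in~\cite{BM09}, we find an approximate order and then reach the optimum by dynamic programming. There the table is exponential in the maximum dislocation, which is of order $\log n$. The relevant quantity is much smaller: it is the number $d$ of elements that cross a given cut. We show that $d=O(\sqrt{\log n})$ at every cut of an optimal order. The table can then be made subexponential in $\log n$, in the manner of the worst-case algorithms of Feige~\cite{Fei09}, Karpinski and Schudy~\cite{KS10}, and especially Fomin and Pilipczuk~\cite{FP13}.

For optimal time we need more. The table must have bounded size at an average cut, so the algorithm has to learn from the data which cuts are difficult.

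\subsubsection{Mallows reconstruction}
Here the data give an explicit bound at each cut, in terms of the average positions of the elements. The bound has an exponential tail and the table is subexponential in it.

\subsubsection{Noisy signal aggregation}
We design a local test which, when it passes, {\em proves} that the current bound $d$ at a cut may be replaced by $d/2$. The test fails with probability about $\exp(-d^{1.04})$, and a failure leaves a table of size $\exp(O(d\log d))$. Thus the expected table size is bounded.

The test, and the construction of the approximate order, both split a window into {\em tiles}, which are pairs of short blocks. Each tile is solved exactly by table lookup. In the approximate order, this turns any error rate below $1/2$ into a vanishing one. In the test, the sum of the tile optima bounds what an optimal order can gain by moving elements across the cut.

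\subsection{Distances between rankings}

In the analysis we take the true order to be the identity. For an integer $j$ we write $[j]=\{a\in[n]:a\le j\}$ and $\si[j]=\{a:\si(a)\le j\}$. Intervals are intersected with $[n]$, and lengths are rounded up to integers. We set $q(a,a)=0$. For a set $G$ of ordered pairs, $q(G)$ is the sum of their scores. The sums $q(a,U)$, $q(U,a)$ and $q(U,U')$ are defined in the same way, as are sums of other functions of pairs. Put
\[
G(T,\si)=\{(a,c):a\in T,\ c\notin T,\ \si(c)<\si(a)\},\qquad K_j(\si)=|G([j],\si)|.
\]

\begin{claim}\label{cl:basic}
\begin{enumerate}[(a)]
\item If $|T|=k$, then $|G(T,\si)|=\sum_{a\in T}\si(a)-\binom{k+1}2\ge|\si[k]\setminus T|^2$.
\item $|\si(a)-a|\le\max_jK_j(\si)$ for every $a$.
\item If $\si$ is optimal, then for all $T$ and $j$ the pairs $(a,c)\in G(T,\si)$ with $\si(c)>j$ have total score at most $0$. In particular $q(G(T,\si))\le0$.
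\end{enumerate}
\end{claim}

\begin{proof}
(a) The $i$-th element of $T$ in $\si$, say $a$, follows $\si(a)-i$ elements outside $T$. Also, all of $\si[k]\setminus T$ precedes all of $T\setminus\si[k]$.
(b) If $\si(a)>a$, then at least $\si(a)-a$ larger elements precede $a$, so $K_a(\si)\ge\si(a)-a$. The other case is symmetric.
(c) Among the positions after $j$, move the elements of $T$ to the front, keeping the order within $T$ and within its complement. This reverses exactly the stated pairs, and changes $s_q$ by twice their score.
\end{proof}

\begin{Definition}
A set $U$ is {\em $(L,d)$-close} to $\tau[j]$ if $|U|=|\tau[j]|$, $\tau[j-L]\subset U\subset\tau[j+L]$ and $|U\setminus\tau[j]|\le d$.
\end{Definition}

There are at most $(L+1)^{2d}$ such sets.

\section{Sorting a list with few possible prefixes}\label{sec:dp}

The following is the standard dynamic program over prefixes (see~\cite{FP13}). We state it with a separate bound for each position.

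\begin{lemma}\label{lem:dp}
Suppose we are given an order $\tau$ and, for $0\le k\le n$, a list $\cF_k$ of at most $F_k$ sets of size $k$, where $F_k\ge2$. Each $S\in\cF_k$ satisfies $\tau[k-F_k]\subset S\subset\tau[k+F_k]$ and is specified by its difference from $\tau[k]$. If some optimal $\si$ has $\si[k]\in\cF_k$ for all $k$, then an optimal order can be found in time $\sum_kF_k^{O(1)}$.
\end{lemma}

\begin{proof}
Draw an arc from $S\in\cF_{k-1}$ to $S\cup\{a\}\in\cF_k$, with length $q(a,\{c\in S:\tau(c)>\tau(a)\})$. A path from $\emptyset$ to $[n]$ describes an order $\si$ and has length $(s_q(\tau)-s_q(\si))/2$. So a shortest path gives an optimal order. The length of an arc has at most $2F_{k-1}$ terms, and layer $k$ is processed in time $(F_{k-1}+F_k)^{O(1)}$.
\end{proof}

\section{Aggregation of noisy orders}

Let $\bar\pi(a)=\frac1r\sum_i\pi_i(a)$, and let $\tau$ sort the elements by $\bar\pi$. Define
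\[
B_k=\Big\lfloor2\sum_{a\in\tau[k]}\bar\pi(a)-k(k+1)\Big\rfloor\qquad(0\le k\le n).
\]
With counting sort, all of these are computed in time $O(rn)$.

\begin{lemma}\label{lem:B}
Every optimal $\si$ satisfies $|G(\tau[k],\si)|\le B_k\le\frac2r\sum_iK_k(\pi_i)$.
\end{lemma}

\begin{proof}
Let $T=\tau[k]$ and $G=G(T,\si)$. By Claim~\ref{cl:basic}(c),
\[
0\ge q(G)=r|G|-2\sum_i|G\cap G(T,\pi_i)|.
\]
Hence $|G|\le\frac2r\sum_i|G(T,\pi_i)|$, and by Claim~\ref{cl:basic}(a) the integer part of the right side is $B_k$. The second inequality holds because $\sum_{a\in\tau[k]}\bar\pi(a)\le\sum_{a\in[k]}\bar\pi(a)$.
\end{proof}

\begin{lemma}\label{lem:worst}
For arbitrary rankings, an optimal order can be found in time $O(r\sum_je^{C\sqrt{B_j+1}})$, where $C\ge1$ is an absolute constant.
\end{lemma}

\begin{proof}
Rename the elements so that $\tau$ is the identity. Fix $k$, and let $B=B_k^*=\max\{B_j:|j-k|\le B_j\}$. Let $S=\si[k]$ with $\si$ optimal, and let $a_1<\dots<a_u$ be the elements of $[k]\setminus S$. Then $u^2\le B_k\le B$.

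We argue as in~\cite{FP13}. For $j=a_i$, the set $S$ omits $i$ elements of $[j]$ and contains $k-j+i$ elements outside $[j]$. So $i(k-j+i)\le B_j$. In particular $k-j\le B_j$, and therefore $B_j\le B$. Thus the numbers $t_i=k+1-a_i$ satisfy
\begin{equation}\label{eq:hyp}
t_1>\dots>t_u\ge1,\qquad u^2\le B,\qquad t_i\le B/i .
\end{equation}
By symmetry the same holds for the numbers $c-k$ with $c\in S\setminus[k]$.

Condition \eqref{eq:hyp} implies $\sum_i\sqrt{t_i}\le2\sqrt{Bu}\le2B^{3/4}$. For $B\ge1$ put $\theta=B^{-1/4}$. The number of solutions of \eqref{eq:hyp} is at most
\[
e^{2\theta B^{3/4}}\prod_{t\ge1}(1+e^{-\theta\sqrt t})\le\exp(2\theta B^{3/4}+2\theta^{-2})=e^{4\sqrt B},
\]
and they can be listed by backtracking. We apply Lemma~\ref{lem:dp} with $F_k=2e^{8\sqrt{B_k^*}}$, spending time $O(r)$ on each score. Each $B_j$ serves as $B_k^*$ for at most $2B_j+1$ values of $k$, and the bound follows.
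\end{proof}

\begin{lemma}\label{lem:maltail}
If $\pi'$ is a Mallows sample, then $\E\,e^{\be K_k(\pi')/2}\le e^{4/\be}$. The restrictions of $\pi'$ to disjoint intervals of elements are independent.
\end{lemma}

\begin{proof}
An order consists of its restriction to $[k]$, its restriction to the complement, and a way to interleave them. Its number of inversions is the sum of those of the two restrictions and $K_k$. So the three parts are independent and the restrictions are Mallows samples. Iterating gives the second statement.

An interleaving with $K_k=t$ is determined by a partition of the integer $t$, and it has probability at most $e^{-\be t}$. Hence the expectation is at most
\[
\prod_{j\ge1}(1-e^{-\be j/2})^{-1}=\exp\Big(\sum_{m\ge1}\frac1{m(e^{\be m/2}-1)}\Big)\le e^{4/\be}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mallows}]
The function $f(t)=e^{C\sqrt{2t+1}}$ is increasing and convex for $t\ge0$. By Lemmas~\ref{lem:B} and~\ref{lem:worst} and Jensen's inequality, the time is $O(\sum_iY_i)$, where $Y_i=\sum_{k=1}^nf(K_k(\pi_i))$. Since $C\sqrt{2t}\le\be t/2+C^2/\be$, Lemma~\ref{lem:maltail} gives $\E f(K_k)\le\mu:=e^{C+(C^2+4)/\be}$. This bounds the expected time. In the same way $\E Y_1^2=O_\be(n^2)$.

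Let $L=\ln^{3/2}n$. Except with probability $n^{-\omega(1)}$ we have $K_k(\pi_1)\le L$ for all $k$. On that event Claim~\ref{cl:basic}(b) shows that $K_k(\pi_1)=K_k'$, where $K_k'$ counts only the pairs inside $(k-2L,k+2L]$ and is capped at $L$. The variables $f(K_k')$ are at most $n^{o(1)}$, and they are independent within each residue class modulo $4L$. Hoeffding's inequality in each class gives $\P[Y_1>(\mu+1)n]=n^{-\omega(1)}$. By Cauchy--Schwarz, $\E(Y_1-(\mu+1)n)^+=n^{-\omega(1)}$. Markov's inequality now gives $\sum_iY_i\le(\mu+2)rn$ except with probability $n^{-\omega(1)}$, uniformly in $r$.
\end{proof}

\section{Aggregation of noisy comparisons}

We first prove Theorem~\ref{thm:dist}. Section~\ref{sec:ref} constructs an approximate order $\tau$ that is very accurate at most places. Section~\ref{sec:cert} shows how to certify that the optimal orders are close to $\tau$, and Section~\ref{sec:alg} bounds the total cost.

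\subsection{The distance from an optimal order to the true order}

\subsubsection{Upper bounds}

A fixed set of $K$ correctly oriented pairs has nonpositive score with probability at most $e^{-\ga K}$. We show that at the worst cut of an order, only $e^{o(K)}$ sets can occur.

\begin{lemma}\label{lem:entropy}
Fix $k$ and $K\ge1$. As $\si$ ranges over the orders with $K_k(\si)=\max_jK_j(\si)=K$, the set $G([k],\si)$ takes at most $\exp(O(K^{3/4}\ln(K+1)))$ values.
\end{lemma}

\begin{proof}
By Claim~\ref{cl:basic}, all dislocations are at most $K$ and each $\si[j]$ is $(K,\sqrt K)$-close to $[j]$. So a prefix of given length is described by $O(\sqrt K\ln(K+1))$ bits.

Let $m=K^{3/4}$. Call $a$ {\em far} if $a\le k$ and $\si(a)>k+m$, or if $a>k$ and $\si(a)\le k-m$. A far element lies in at least $m$ pairs of $G([k],\si)$, so there are at most $2K/m$ far elements. Each of them, and its position, is within $K$ of $k$. Record
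\begin{itemize}
\item the prefix $\si[k-m]$;
\item the element in each position of $(k-m,k+m]$;
\item each far element, its position, and the prefix that ends with it.
\end{itemize}
This takes $O(K^{3/4}\ln(K+1))$ bits. The record determines the predecessors of every $a\le k$ with $\si(a)>k$, and of every $c>k$ with $\si(c)\le k$. Each pair of $G([k],\si)$ contains such an element, so the record determines this set.
\end{proof}

\begin{lemma}\label{lem:K}
Except with probability $n^{-\al}/2$, every optimal $\si$ has $K_j(\si)\le(1+\al+o(1))\ga^{-1}\ln n$ for all $j$.
\end{lemma}

\begin{proof}
By Claim~\ref{cl:basic}(c) and Lemma~\ref{lem:entropy}, the probability that an optimal order has $\max_jK_j\ge t$ is at most
\[
n\sum_{K\ge t}\exp\big(-\ga K+O(K^{3/4}\ln(K+1))\big)=n\,e^{-(\ga-o(1))t}\qquad(t\to\infty).\qedhere
\]
\end{proof}

With Claim~\ref{cl:basic}(b), this gives the bound on the maximum in Theorem~\ref{thm:dist}. For the sum, let $\inv(\si)$ be the number of inversions. An order $\si$ scores at least as well as the identity with probability at most $e^{-\ga\inv(\si)}$. So the probability that an optimal order has at least $t$ inversions is at most
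\[
e^{-\ga t/2}\sum_\si e^{-\ga\inv(\si)/2}\le e^{-\ga t/2}(1-e^{-\ga/2})^{-n}.
\]
This is below $e^{-n}$ for a suitable $t=O_\ga(n)$. Finally $\sum_a|\si(a)-a|\le2\inv(\si)$~\cite{DG77}.

\subsubsection{The matching lower bound}

Consider SNSA with the scores rescaled to $\pm1$. Fix $\ve\in(0,1/2)$ and a small $\delta>0$, and let $t=(1-\ve)\ga^{-1}\ln n$. For $t<a\le n-t$ put $W_a(j)=q(a,[j])-q(a,[a])$. This is a walk with positive drift in both directions away from $a$. Let $E_a$ be the event that
\begin{align*}
|W_a(a+i)+\delta i|&\le\ve\delta t/4&&(0\le i\le t),\\
W_a(j)&\ge-\delta t/2&&(a-t\le j\le a).
\end{align*}
The second condition has probability $1-o(1)$ and is independent of the first. The first would have probability $1-o(1)$ if the steps had mean $-\delta$. Under that law each path has probability at most $2^{-t}(1+\delta)^t$. Under the actual law, each path satisfying the first condition has probability at least $2^{-t}e^{-\ga t-O_\la(\delta t)}$. Hence $\P[E_a]\ge n^{-1+\ve/2}$ if $\delta$ is small enough. The events $E_a$ for multiples $a$ of $3t$ are independent, so with probability $1-o(1)$ one of them occurs.

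Suppose that $E_a$ occurs and that an optimal $\si$ has $|\si(a)-a|\le(1-\ve)t$. By Lemma~\ref{lem:K} and Claim~\ref{cl:basic}(a), we may assume that each prefix of $\si$ differs from the true prefix in $O_\la(\sqrt{\ln n})$ elements. Moving $a$ to position $a+t$ then increases the score by at least
\[
2\big(W_a(\si(a))-W_a(a+t)\big)-O_\la(\sqrt{\ln n})\ge\ve\delta t/2-O_\la(\sqrt{\ln n})>0,
\]
a contradiction. Letting $\ve\to0$ here, and $\al\to0$ in the upper bound, completes the proof of Theorem~\ref{thm:dist}.\qed

\subsection{An approximate order}\label{sec:ref}

From now on $\ga\le1$. A {\em scale} is a power of two. Let $D$ be the least scale that is at least $100(\al+4)\ga^{-1}\ln n$, and let $x_0=128D$. We use only scales between $x_1$ and $x_0$, where $x_1=x_1(\ga)$ is a large constant scale. It is chosen so that all the inequalities below between powers of a scale, logarithms and constants hold.

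\subsubsection{Typical neighborhoods}

At scale $x$ let $M=7\ln x$. Obtain $\tq(a,c)$ by clipping $q(a,c)$ to $[-M,M]$ and rounding toward zero to a multiple of $\ga/8$. The rounded scores are antisymmetric. With $h(a,c)=\max(0,-q(a,c)-M)$ we have
\begin{equation}\label{eq:round}
q\ge\tq-\ga/8-h .
\end{equation}
For $a<c$ define $w(a,c)=\min(q(a,c),\ln(8e/\ga))-5\ga/8$. This does not depend on the scale, and
\begin{equation}\label{eq:w}
\tq(a,c)\ge\ga/2+w(a,c),\qquad \E\,e^{-w(a,c)}\le e^{5\ga/8}\Big(e^{-\ga}+\frac\ga{8e}\Big)\le1 .
\end{equation}
So $\P[w(H)\le-t]\le e^{-t}$ for every fixed set $H$ of such pairs. Let
\[
\xi(a)=\max_{0\le t\le2x_0}\max\{-w(a,(a,a+t]),\,-w([a-t,a),a)\},\qquad\rho(a)=\min(2x_0,\,100\xi(a)/\ga).
\]
By the maximal inequality for nonnegative supermartingales, each of the two one-sided maxima exceeds $t$ with probability at most $e^{-t}$.

Given disjoint sets $P,Q$ and an order on $P\cup Q$, consider the pairs $(a,c)$ with $a<c$ that have one element in each set and are inverted by the order. We call this set of pairs a {\em pattern} of length $|P|+|Q|$.

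\begin{Definition}
Let $V=V(k,x)=\{a:|a-k|\le x^3\}$. An element $a$ is {\em exceptional} for $(k,x)$ if $\rho(a)>\max(x,|a-k|^{1/3})$, and {\em ordinary} otherwise. The position $k$ is {\em good} at scale $x$ if
\begin{itemize}
\item[\rm(G1)] at most $x^{0.8}$ elements are exceptional;
\item[\rm(G2)] $w(H)\ge-x^{1.8}$ for every union $H$ of patterns inside $V$ of total length at most $x^{1.7}$.
\end{itemize}
It is {\em very good} at scale $x$ if in addition
\begin{itemize}
\item[\rm(G3)] $\rho(a)\le\max(x^{1.05},|a-k|^{1/3})$ for all $a$;
\item[\rm(G4)] for all $a\in V$ and intervals $I\subset V$, we have $w(a,I)\ge-x^{1.05}$ if $I$ lies above $a$, and $w(I,a)\ge-x^{1.05}$ if $I$ lies below $a$;
\item[\rm(G5)] the sum of $h(a,c)$ over the pairs $a<c$ in $V$ is at most $x^{1.05}$.
\end{itemize}
\end{Definition}

These conditions involve only the scores among elements within $9x_0^3$ of $k$.

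\begin{lemma}\label{lem:good}
At scale $x$, a position fails to be good with probability at most $\exp(-x^{1.7})$. It fails to be very good with probability at most $\exp(-x^{1.04})$.
\end{lemma}

\begin{proof}
For $y\ge x_1$ we have
\[
\sum_a\exp\big(-\tfrac\ga{100}\max(y,|a-k|^{1/3})\big)\le e^{-\ga y/200}.
\]
So (G3) fails with probability at most $2\exp(-\ga x^{1.05}/200)$. The right-hand maxima of different elements use disjoint pairs and are independent, as are the left-hand maxima. If (G1) fails, then one side accounts for at least $x^{0.8}/2$ exceptional elements. This has probability at most $2\exp(-\ga x^{1.8}/400)$.

To describe a set $H$ in (G2), list the elements of each pattern in order, marking the side of each element and the end of each pattern. There are at most $(4|V|+1)^{x^{1.7}}$ descriptions, and each violates (G2) with probability at most $\exp(-x^{1.8})$. Condition (G4) concerns $O(x^9)$ sums, each of which violates it with probability at most $\exp(-x^{1.05})$. For (G5), note that $\E e^{h(a,c)}\le1+e^{-M}=1+x^{-7}$ and that there are at most $3x^6$ pairs. So (G5) fails with probability at most $2\exp(-x^{1.05})$.
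\end{proof}

\subsubsection{Refining an order}

Suppose that $\tau_{x_0}$ is an order with maximum dislocation at most $x_0$. It may depend on the scores in any way. For $x=x_0,x_0/2,\dots,2x_1$ we obtain $\tau_{x/2}$ from $\tau_x$ as follows. Re-sorting in shrinking windows is also the plan of~\cite{KPSW11,GLLP19}; it is the first step below that removes their restriction on the noise.

\begin{enumerate}
\item Cut $\tau_x$ into blocks of $b=x^{0.4}$ consecutive elements. Two distinct blocks form a {\em tile} if they contain elements at most $2x$ positions apart. For each tile, find an order of its elements that maximizes the total rounded score of the pairs between the two blocks, and orient these pairs accordingly. Orient all other pairs as in $\tau_x$. Let $y(a)$ be one plus the number of elements oriented before $a$, and let $Y_j=\{c:y(c)\le j\}$.
\item Let $z(a)$ be a position $j\in[n]$ with $|j-\tau_x(a)|\le x$ that minimizes $\tq(a,Y_j)$. Sort the elements by $z$ to get $\tau_{x/2}$.
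\end{enumerate}

The output is $\tau=\tau_{x_1}$. We always have $|y(a)-\tau_x(a)|\le3x$ and $|\tau_{x/2}(a)-\tau_x(a)|\le2x$. Hence
\begin{equation}\label{eq:drift}
|\tau_{x'}(a)-\tau_x(a)|\le4x\qquad\text{for all }x'\le x .
\end{equation}

A tile is described by at most $b^2=O(D^{0.8})$ rounded scores, each taking $O_\ga(\ln D)$ values. So there are $n^{o(1)}$ possible tiles, and we solve them all in advance by brute force in time $n^{o(1)}$. A tile then costs only the time to read it. Step 2 needs only the differences between the values $\tq(a,Y_j)$, which involve $O(x)$ elements. Thus round $x$ takes time $O(xn)$, and all the rounds take time $O(Dn)$.

\begin{lemma}\label{lem:refine}
Suppose that $k$ is good at all scales in $[x,x_0]$. Then
\begin{enumerate}[(a)]
\item $|\tau_x(a)-a|\le x$ for every $a\in V(k,x)$ with $\rho(a)\le x$;
\item $|\tau_{x'}(a)-a|\le10\max(x,|a-k|^{1/3},\rho(a))$ for every $a$ and every $x'\le x$.
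\end{enumerate}
\end{lemma}

\begin{proof}
Part (b) follows from (a) at the scales $v\ge x$. Indeed, let $v$ be the least scale that is at least the maximum in (b). If $v\le x_0$, then (a) at scale $v$ and \eqref{eq:drift} bound the dislocation by $5v$. Otherwise the maximum exceeds $x_0$, and \eqref{eq:drift} gives the bound $5x_0$.

Part (a) holds at $x_0$. We assume (a) and (b) at $x$ and prove (a) at $x/2$. The word ``ordinary'' refers to $(k,x)$. If $c\notin V$ is ordinary, then by (b) the numbers $\tau_x(c)$, $y(c)$ and $z(c)$ are within $13|c-k|^{1/3}$ of $c$. They lie on the same side of $k$ as $c$, at distance more than $0.9x^3$, so such elements play no part below. If $c\in V$ is ordinary, then $|\tau_x(c)-c|\le x$.

We first show that
\begin{equation}\label{eq:Y}
|Y_j\,\triangle\,[j]|\le x^{0.95}\qquad\text{whenever }|j-k|\le x^3/2 .
\end{equation}
Let $A$ be the set of ordinary elements within $4x$ of $j$. It contains all the ordinary elements of $Y_j\triangle[j]$. For $c\in A$, the error $|y(c)-c|$ is at most the number of wrongly oriented pairs containing $c$. If such a pair does not come from a tile, then its other element is exceptional or is in the block of $c$. This accounts for at most $x^{0.8}+b$ pairs.

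Let $H$ be the set of wrongly oriented pairs, written in their true order, in all the tiles that meet $A$. These tiles occupy positions within $8x$ of $j$, so there are $O(x^2/b^2)$ of them. The order chosen for a tile is at least as good as the true order, so $\tq(H)\le0$. Delete from $H$ the $O(x^{1.8})$ pairs that contain an exceptional element. The remaining set $H'$ has $\tq(H')\le O(Mx^{1.8})$. It is a union of patterns inside $V$ of total length $O(x^2/b)\le x^{1.7}$. By \eqref{eq:w} and (G2), $\tq(H')\ge\frac\ga2|H'|-x^{1.8}$. Hence $|H|=O(Mx^{1.8}/\ga)$, and
\[
\sum_{c\in A}|y(c)-c|=O(Mx^{1.8}/\ga).
\]
An element $c\in Y_j\triangle[j]$ has $|y(c)-c|\ge|c-j|$, so $t$ such elements of $A$ contribute at least $(t^2-1)/4$ to this sum. Adding the exceptional elements gives \eqref{eq:Y}.

Now let $a$ be ordinary with $|a-k|\le x^3/3$, so that $\xi(a)\le\ga x/100$. The position $a$ is a candidate for $z(a)$, and every candidate $j$ is within $2x$ of $a$. By \eqref{eq:w} and \eqref{eq:Y},
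\[
\tq(a,Y_j)-\tq(a,Y_a)\ge\frac\ga2(|j-a|-1)-\xi(a)-2Mx^{0.95}.
\]
This is positive when $|j-a|>x/10$. So $|z(a)-a|\le x/10$. The other ordinary elements $c\in V$ have $|z(c)-c|\le2x$.

Finally let $a\in V(k,x/2)$ with $\rho(a)\le x/2$. Any ordinary element that $\tau_{x/2}$ inverts with $a$ is within $x/5$ of $a$. Therefore $|\tau_{x/2}(a)-a|\le2x/5+x^{0.8}\le x/2$.
\end{proof}

\begin{corollary}\label{cor:tau}
Suppose that $k$ is good at all scales in $[x,x_0]$, and let $|j-k|\le x^3/2$. Then $|[j]\setminus\tau[j]|\le11x$. If $k$ is also very good at scale $x$, then $[j]$ is $(10x^{1.05},11x)$-close to $\tau[j]$, and every $a$ with $|\tau(a)-k|\le x^3/2$ lies in $V(k,x)$ and has dislocation at most $10x^{1.05}$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:refine}(b), an ordinary element of $[j]\setminus\tau[j]$ lies in $(j-10x,j]$. There are at most $x^{0.8}$ other elements. Under (G3), the same lemma bounds the dislocation by $10x^{1.05}$ inside $V$. It also shows that each $a\notin V$ stays on its own side of $k$, with $|\tau(a)-k|>0.9x^3$.
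\end{proof}

\subsubsection{Inserting elements}

It remains to find $\tau_{x_0}$. We insert random batches of doubling size by searching interleaved blocks, following~\cite{GLLP19,GLLP25}. The search is the backtracking walk of~\cite{FRPU94}, which is also used in~\cite{BM09}. We include the argument because we need it for general scores and with the right dependence on $\ga$.

\begin{lemma}\label{lem:insert}
Except with probability $n^{-\al-1}$, an order with maximum dislocation at most $x_0$ can be found in time $O(Dn)$.
\end{lemma}

\begin{proof}
Let $m=\lceil\log_2n\rceil$ and $A_m=[n]$. Obtain $A_{i-1}$ from $A_i$ by keeping each element with probability $1/2$. By Chernoff bounds, except with probability $n^{-\al-3}$ we have $|A_0|\le D$ and $\sum_i|A_i|\le3n$, and any $128D$ elements that are consecutive in the true order of $A_i$ include more than $24D$ elements of $A_{i-1}$. Fix such sets.

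Suppose that we have a list of $A_{i-1}$ with maximum dislocation at most $D$, computed from the scores inside $A_{i-1}$. Any list of $A_0$ will do. For $a\in A_i$ let $R(a)$ be the number of elements of $A_{i-1}$ smaller than $a$. We estimate $R(a)$ within $12D$. For $a\in A_{i-1}$ we use its position in the list.

For a new element $a$, cut the list into blocks of length $2D$, ignoring an incomplete last block. Form three classes from the blocks whose indices are $0$, $2$ and $4$ modulo $6$. At most two consecutive blocks meet the positions $(R(a)-D,R(a)+D]$, and every other block lies entirely on one side of $a$. So at least two classes are {\em clean}, in the sense that they avoid these positions. To compare $a$ with a block, take the sign of $q(a,U)$ for a set $U$ of $8/\ga$ elements of the block not yet compared with $a$. In a clean class this errs with probability at most $e^{-8}$, conditionally on the past.

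For each class take a balanced search tree whose leaves are the gaps between its blocks, and extend each leaf by an infinite path. Walk for $N=(\al+4)\ln n$ steps from the root. In a step, compare $a$ with the blocks that bound the current range, if they exist. Move up if an answer puts $a$ outside the range. Otherwise move down, using a third comparison to choose the child if there are two. The walk uses at most $27N/\ga\le2D$ elements of any block.

In a clean class, a step with correct answers moves toward the infinite end of the correct path. More than $N/4$ steps contain an error with probability at most $2^N(3e^{-8})^{N/4}\le e^{-N}$. Otherwise the net progress is at least $N/2\ge\lceil\log_2n\rceil$, and the walk ends on the correct path. Report the last position of the block below the gap found, or $0$ if there is none. For a clean class this lies in $[R(a)-12D,R(a)]$. So does the median of the three reports.

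Sort $A_i$ by the estimates. If $a<a'$ are inverted, then $R(a')-R(a)\le24D$, so their ranks in $A_i$ differ by less than $128D$. The new list therefore has maximum dislocation at most $x_0$. If $i=m$ we stop. Otherwise we refine the list of $A_i$ down to scale $D$. Except with probability $3n^{-\al-3}$, all positions of $A_i$ are good at all scales in $[D,x_0]$ and all elements have $\rho\le D$. Lemma~\ref{lem:refine}(a) then restores the bound $D$. Stage $i$ takes time $O(D|A_i|)$, and a union bound completes the proof.
\end{proof}

\subsection{Certifying that the optimum is close}\label{sec:cert}

The arguments of this subsection are deterministic and do not involve the true order. For this subsection only, we rename the elements so that $\tau$ is the identity.

Let $d_0$ be the least scale that is at least $D^{0.6}$. Put $L_{d_0}=6x_0$, and $L_d=d^{1.3}$ for scales $d<d_0$. A position $j$ is {\em $d$-safe} if $\si[j]$ is $(L_d,d)$-close to $[j]$ for every optimal $\si$. Positions $j\le0$ and $j\ge n$ are always safe.

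Fix a scale $d\le d_0$, take $\tq$, $h$ and $M$ at scale $d$, and put
\[
L=L_d,\qquad s=d^{1.1},\qquad\ell=d^{1.2},\qquad b=d^{0.8}.
\]
Note that $4\ell\le L\le d^2/2$ and $2\ell\le L_{d/2}$.

\begin{Definition}
An element $a$ is {\em regular} if, for $R=(a+2s,a+2L]$,
\[
h(a,R)\le s\qquad\text{and}\qquad\tq(a,I)\ge\tfrac\ga2|I|-s\ \text{ for all intervals }I\subset R,
\]
and the same bounds hold for $h(R',a)$ and $\tq(I,a)$, $I\subset R'$, where $R'=[a-2L,a-2s)$.
\end{Definition}

\begin{Definition}
Let $0<k<n$ and $W=(k-3\ell,k+3\ell]$. A {\em witness} at $k$ is a set $T$ that is $(s,d/8)$-close to $[k]$ and has the following properties.
\begin{itemize}
\item[\rm(W1)] $h(T\cap W,W\setminus T)\le s$.
\item[\rm(W2)] Cut each of $T\cap W$ and $W\setminus T$ into blocks of $b$ consecutive elements, the last possibly shorter. For a block $P$ of the first set and a block $Q$ of the second, let $\mu(P,Q)$ be the minimum of $\tq(H)-\frac\ga2|H|$ over the sets
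\[
H=\{(a,c)\in P\times Q:c\text{ precedes }a\}
\]
given by the orders of $P\cup Q$. Then $\sum_{P,Q}\mu(P,Q)\ge-d^{1.8}$.
\end{itemize}
\end{Definition}

Regularity is checked in time $O(L)$ by prefix sums. Since $b^2=O(D^{0.96})$, all possible values $\mu(P,Q)$ can again be tabulated in time $n^{o(1)}$. A candidate $T$ is then checked in time $O(\ell^2)=O(d^{2.4})$.

We allow a choice of $T$ because the scores are unbounded. If $\tau$ inverts a pair with a huge score across $k$, then $T=[k]$ fails (W1), although the true prefix is likely to pass.

\begin{lemma}\label{lem:range}
Suppose that within distance $2L$ of $k$ all positions are $d$-safe and all elements are regular. If $T$ is a witness at $k$, then $\si[k-\ell]\subset T\subset\si[k+\ell]$ for every optimal $\si$.
\end{lemma}

\begin{proof}
By symmetry it suffices to prove the second inclusion. Let $N(j)=|T\setminus\si[j]|$. Since $T\subset[k+s]$, safety gives $N(k+3s)\le d$.

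Fix $j\in[k+3s,k+\ell]$ and an element $a\in T$ with $p=\si(a)>j$. Safety at $j$ gives $a>j-L$, so $a$ is regular. Safety at $a+L$ gives $p\le a+L$. Let
\[
U=(\si[p]\setminus\si[j])\setminus T,\qquad I=(j,p].
\]
The interval $I$ is disjoint from $T$ and is contained in $R=(a+2s,a+2L]$. Safety at $j$ and $p$ gives $|U\triangle I|\le4d$ and $U\subset[a+2L]$. If $c\in U\setminus R$, then $k-s<c\le a+2s\le k+3s$, so both $a$ and $c$ are in $W$. Regularity and (W1) therefore give $h(a,U)\le2s$. By \eqref{eq:round}, and since $|U|\le p-j$,
\[
q(a,U)\ge\frac\ga2(p-j)-s-4dM-\frac\ga8(p-j)-2s\ge\frac\ga4(p-j)-4s .
\]
By Claim~\ref{cl:basic}(c), the sum of $q(a,U)$ over the $N(j)$ choices of $a$ is at most $0$. So the average of $p-j$ is at most $16s/\ga$, and
\[
N(j+32s/\ga)\le N(j)/2 .
\]
After $1+\log_2d$ such steps from $k+3s$ we have $N=0$, and we have not passed $k+\ell$.
\end{proof}

\begin{lemma}\label{lem:halve}
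Suppose that within distance $4L$ of $j$ all positions are $d$-safe and all elements are regular. Suppose also that there is a witness at every multiple of $d/4$ in $(0,n)$ within distance $L$ of $j$. Then $j$ is $(d/2)$-safe.
\end{lemma}

\begin{proof}
Let $\si$ be optimal. For every multiple $k$ of $d/4$ within $L$ of $j$ there is a set $T_k$, $(s,d/8)$-close to $[k]$, with $\si[k-\ell]\subset T_k\subset\si[k+\ell]$. For $0<k<n$ this is Lemma~\ref{lem:range}, and otherwise we take $T_k=[k]$.

Given $i$ with $|i-j|\le2\ell$, choose such a $k$ with $i-\ell-d/4<k\le i-\ell$. Then $[i-2\ell]\subset[k-s]\subset T_k\subset\si[i]$. With the symmetric argument we obtain
\begin{equation}\label{eq:sandwich}
[i-2\ell]\subset\si[i]\subset[i+2\ell]\qquad(|i-j|\le2\ell).
\end{equation}

Now choose a multiple $k$ of $d/4$ with $|k-j|\le d/4$. We claim that $|\si[k]\setminus[k]|\le d/4$. This is trivial unless $0<k<n$. In that case let $G=G(T_k,\si)$. Both elements of any pair in $G$ have positions in $(k-\ell,k+\ell]$, so by \eqref{eq:sandwich} they lie in $W$. The intersection of $G$ with $P\times Q$ is one of the sets in the definition of $\mu(P,Q)$. Hence Claim~\ref{cl:basic}(c), \eqref{eq:round}, (W1) and (W2) give
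\[
0\ge q(G)\ge\tq(G)-\frac\ga8|G|-s\ge\frac{3\ga}8|G|-d^{1.8}-s .
\]
Thus $|G|\le(d/8)^2$. By Claim~\ref{cl:basic}(a), $|\si[k]\setminus T_k|\le d/8$, and the claim follows.

The quantity $|\si[i]\setminus[i]|$ changes by at most one when $i$ does, so $|\si[j]\setminus[j]|\le d/2$. Together with \eqref{eq:sandwich} for $i=j$, this proves the lemma.
\end{proof}

\subsection{The algorithm and its running time}\label{sec:alg}

We return to naming the elements by their true ranks. The algorithm is as follows.

\begin{enumerate}
\item Compute $\tau_{x_0}$ by Lemma~\ref{lem:insert} and refine it to $\tau$. Give every position the {\em level} $d_0$.
\item For $d=d_0,d_0/2,\dots,128x_1$ do the following.
\begin{enumerate}
\item Test every element for regularity.
\item At each multiple $k$ of $d/4$ in $(0,n)$, search for a witness. For $v=1,2,4,\dots,d/8$ in turn, try all the sets that are $(v^{1.1},v)$-close to $\tau[k]$. Stop at the first witness.
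\item Lower the level of $j$ to $d/2$ if the hypotheses of Lemma~\ref{lem:halve} have been verified. Here a position in $(0,n)$ counts as $d$-safe if its level is at most $d$.
\end{enumerate}
\item Let $d(k)$ be the final level of $k$. Apply Lemma~\ref{lem:dp}, taking for $\cF_k$ the sets that are $(L_{d(k)},d(k))$-close to $\tau[k]$.
\end{enumerate}

Let $X(k)$ be the least scale $x\ge x_1$ such that $k$ is very good at all scales in $[x,x_0]$. If $k$ is not very good at $x_0$, set $X(k)=2x_0$. Let $\bar X(k)=\min(X(k),d_0)$. These variables are functions of the scores near $k$, and are used only in the analysis.

\begin{lemma}\label{lem:complete}
Assume that $\tau_{x_0}$ has maximum dislocation at most $x_0$. Then $d(k)\le64\bar X(k)$, and every search for a witness at $k$ ends with $v\le16\bar X(k)$.
\end{lemma}

\begin{proof}
Consider a round $d\ge128X(k)$. We show that all its tests within $3d^2$ positions of $k$ succeed. These tests look only at positions within $4d^2$ of $k$. Apply Corollary~\ref{cor:tau} with $x=d/128$, noting that $4d^2\le x^3/2$. The elements in these positions lie in $V(k,d)$ and have dislocation at most $s$. For these positions $j$, the true prefix $[j]$ is $(10x^{1.05},11x)$-close to $\tau[j]$. Below we use (G2), (G4) and (G5) at scale $d$.

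First consider the regularity of an element $a$. If $\tau(c)-\tau(a)>2s$, then $a<c$. So the bound on $h$ follows from (G5). An interval $I=\tau[p]\setminus\tau[j]$ with $j\ge\tau(a)+2s$ differs in at most $44x\le d$ elements from the true interval $(j,p]$, which lies above $a$. By \eqref{eq:w} and (G4),
\[
\tq(a,I)\ge\frac\ga2|I|-d^{1.05}-Md\ge\frac\ga2|I|-s .
\]
The conditions on the left of $a$ are symmetric.

Next, the true prefix $T=[j]$ is a witness at $j$. All the pairs in $T\times([n]\setminus T)$ are in their true order, so (W1) follows from (G5). The minimizers in (W2) are disjoint patterns of total length $O(\ell^2/b)=O(d^{1.6})$. So (W2) follows from \eqref{eq:w} and (G2). The set $[j]$ is among those tried for $v=16x=d/8$, so the search succeeds.

It follows by induction that after each round $d\ge128X(k)$, all positions within $d^2$ of $k$ have level at most $d/2$. Indeed, lowering their levels requires successful tests, and levels at most $d$, only within distance $d^2+4L_d\le3d^2\le(2d)^2$ of $k$. Since also $d(k)\le d_0$, we get $d(k)\le64\bar X(k)$.

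For the last statement, suppose first that $d\ge128X(k)$. By Corollary~\ref{cor:tau} with $x=X(k)$, the witness $[k]$ is among the sets tried for $v=16X(k)$. In the other rounds, $v\le d/8\le16\bar X(k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
{\em Correctness.} Except with probability $4n^{-\al-1}$, the following three events hold.
\begin{itemize}
\item The order $\tau_{x_0}$ has maximum dislocation at most $x_0$ (Lemma~\ref{lem:insert}).
\item Every optimal $\si$ has $\max_jK_j(\si)\le D$ (Lemma~\ref{lem:K}).
\item Every position is good at all scales in $[d_0/32,x_0]$ (Lemma~\ref{lem:good}, as $d_0^{1.7}\ge D^{1.02}$).
\end{itemize}
On these events, Claim~\ref{cl:basic}, \eqref{eq:drift} and Corollary~\ref{cor:tau} give
\[
|\si(a)-\tau(a)|\le D+5x_0\le L_{d_0},\qquad|\si[j]\setminus\tau[j]|\le\sqrt D+11d_0/32\le d_0
\]
for every optimal $\si$ and all $a$ and $j$. So all positions are $d_0$-safe. By Lemma~\ref{lem:halve}, each position $k$ is $d(k)$-safe at the end. Step 3 therefore returns an optimal order.

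{\em Running time.} Step 1 takes time $O(Dn)$. Steps 2(a) and 2(c) take time $O(n\sum_dL_d)=O(Dn)$, and the tables take time $n^{o(1)}$. For a large absolute constant $C$, put
\[
Z(k)=\exp\big(C\bar X(k)\ln\bar X(k)\big).
\]
By Lemma~\ref{lem:complete}, a search at $k$ tries at most $Z(k)$ sets, and Step 3 takes time $O(\sum_kZ(k))$.

Lemma~\ref{lem:good} gives $\P[X(k)>x]\le2\exp(-x^{1.04})$ for all scales $x\ge x_1$. Hence $\E Z(k)\le C_\ga$ for a constant $C_\ga$. We always have $Z(k)\le\exp(Cd_0\ln d_0)=n^{o(1)}$. The variables $Z(k)$ are independent within each residue class modulo $19x_0^3$. Applying Hoeffding's inequality in each class, we find that for any fixed $A\subset[n]$,
\[
\sum_{k\in A}Z(k)\le C_\ga|A|+n^{0.7}
\]
except with probability $n^{-\omega(1)}$. We use this for $A=[n]$ and, for each $d$, for the multiples of $d/4$. Then Step 3 takes time $O_\ga(n)$, and Step 2(b) takes time
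\[
\sum_{d\le d_0}O(d^{2.4})\big(4C_\ga n/d+n^{0.7}\big)=O_\ga(nd_0^{1.4})=O_\ga(nD^{0.84})=o(Dn).
\]
The total is $O(Dn)=O((\al+1)\ga^{-1}n\log n)$. We halt the algorithm if it exceeds this bound. The total probability of failure is less than $n^{-\al}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:biased}]
We need only the following part of the definition of strong bias in~\cite{BM09}. For every true order and any $m$ pairs with $\ga^{-1}\log n<m\le n$, the sum of their scores, taken in the true direction, is positive with probability more than $1-2^{-\ga m}$.

Let $m=\lfloor\ga^{-1}\log_2n\rfloor+1$. For any $m$ pairs, the sign of this sum distinguishes $\pi$ from its reverse with both error probabilities below $2^{-\ga m}$. By Cauchy--Schwarz, the product of their $m$ Hellinger affinities is at most $2^{1-\ga m/2}\le e^{-\ga m/4}$. So fewer than $m$ pairs have affinity greater than $e^{-\ga/4}$.

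Consider a modified model. Independently for each of these pairs, keep its score with probability $e^{-\ga/2}$, and otherwise replace it by a large constant in the true direction. An affinity is at most $1$, so the modified scores are $(\ga/4)$-separated. No score is replaced with probability at least $e^{-\ga m/2}\ge1/n$. Thus the algorithm of Theorem~\ref{thm:main} with parameters $\ga/4$ and $\al+1$ fails in the original model with probability at most $n\cdot n^{-\al-1}$.
\end{proof}

\subsection{The number of queries}\label{sec:query}

The algorithm reads no more scores than its running time allows. The usual information bound shows that neither quantity can be improved by more than a constant factor.

\begin{proposition}
An algorithm that solves SNSA with probability at least $1/2$ for every true order must make $(\frac1{12}-o(1))\la^{-2}n\ln n$ queries in the worst case.
\end{proposition}

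\begin{proof}
Choose $\pi$ uniformly at random. By Theorem~\ref{thm:dist}, with probability at least $1/3$ the output is pointwise within $O_\la(\ln n)$ of $\pi$. For a given output, at most $(O_\la(\ln n))^n$ orders $\pi$ have this property. By Fano's inequality, the answers carry at least $(\frac13-o(1))n\ln n$ nats of information about $\pi$. A repeated query carries none. A new query carries at most the capacity of the binary symmetric channel with error probability $1/2-\la$, which is at most $4\la^2$ nats.
\end{proof}

\end{document}
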